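\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem*{remm}{Remark}
\newtheorem*{notations}{Notation}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\hfr}{h^{\mathrm{fr}}}
\newcommand{\LA}{L_{\A^1}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Stable motivic homotopy groups by generators and relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14F42}
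\keywords{stable motivic homotopy category, framed correspondences, linkage}

\begin{abstract}
We describe the stable motivic homotopy groups of smooth varieties over any field, and of spheres over any noetherian ring of finite Krull dimension, with no Grothendieck topology and no $\A^1$-homotopies. The generators are ideals $I$ with finite quotient, equipped with generators of $I/I^2$. The relations are elementary changes of variables and of equations, additivity, and the vanishing of monic complete intersections. Over an arbitrary ring, the same group is the complete obstruction to extending a framed ideal from a closed subscheme, and it is left Kan extended from smooth algebras.
\end{abstract}
\maketitle

\section*{Introduction}

Voevodsky introduced framed correspondences in order to obtain a formula for the morphisms in $\SH(k)$. The formula was found by Garkusha and Panin \cite{GP}, using \cite{AGP,GNP}. It was recast in \cite{E1} and extended to imperfect fields in \cite{Dr}. It has three steps: one takes the Suslin complex of a presheaf of framed correspondences, group completes it, and sheafifies for the Nisnevich topology.

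Druzhinin and Sosnilo \cite{DS} proved that in the presence of framed transfers the Nisnevich topology can be weakened. The Zariski topology is enough over a field, and the Zariski fibre topology is enough over a base. Over one-dimensional bases, the formula of Druzhinin, Kolderup and {\O}stv{\ae}r \cite{DKO} needs two further steps, a trivial fibre localisation and a $\Gm$-stabilisation.

We show that all of these steps can be omitted, including the Suslin complex. What remains is a group given by generators and relations, as $K_0$ of a ring is.

Let $B$ be a ring. Let $Y$ be a smooth affine $B$-scheme of relative dimension $d$ with a finite morphism $(x_1,\dots,x_d)\colon Y\to\A^d_B$. The basic examples are $\Spec B$ and $\Gm^d$. For a $B$-algebra $R$ and $n\geq d$, put
\[A_n(R)=\OO(Y_R)[x_{d+1},\dots,x_n].\]
A \emph{framed ideal of codimension $r$} is a finitely generated ideal $I\subset A_n(R)$ such that $A_n(R)/I$ is finite over $R$, together with $n+r$ generators $\omega=(\omega_{1-r},\dots,\omega_n)$ of $I/I^2$. A tuple $\varphi=(\varphi_{1-r},\dots,\varphi_n)$ in $A_n(R)$ is \emph{monic} if
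\[\varphi_i=x_i^{D_i}+(\text{terms of lower degree}),\qquad D_i\geq 1,\quad 1\leq i\leq n.\]
The entries with $i\leq 0$ are arbitrary, and degrees are defined in \S\ref{ss:sums}. The framed ideal $((\varphi),\varphi)$ of a monic tuple is called \emph{principal}.

The \emph{linkage group} $\Lk^r(R;Y)$ is the abelian group generated by the framed ideals of codimension $r$, subject to four relations.
\begin{enumerate}
\item \emph{Stabilisation.} The class of $(I,\omega)$ equals that of $\big((I,x_{n+1}),(\omega,x_{n+1})\big)$.
\item \emph{Elementary moves.} The class is unchanged by a substitution $x_i\mapsto x_i+a$, where $i>d$ and $a$ does not involve $x_i$. It is unchanged by a row operation $\omega_i\mapsto\omega_i+a\omega_j$, where $i\neq j$.
\item \emph{Additivity.} If $I+I'=(1)$, then $[II',(\omega,\omega')]=[I,\omega]+[I',\omega']$.
\item Principal framed ideals have class zero.
\end{enumerate}
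Let $\xi_r=\OO^{d+r}-\Omega_{Y/B}\in K(Y)$, and let $\Th_r(Y)\in\SH(B)$ be its Thom spectrum. If $\Omega_{Y/B}$ is trivial, then $\Th_r(Y)=\Sigma^{2r,r}Y_+$.

\begin{thmX}\label{A}
Let $B$ be a noetherian ring of Krull dimension $\delta$, and let $r>\delta$. For every smooth affine $B$-scheme $X$ there is a natural isomorphism
\[\Lk^r(X;Y)\cong[X_+,\Th_r(Y)]_{\SH(B)}.\]
Every class is represented by one framed ideal. A framed ideal represents zero if and only if stabilisation and elementary moves turn it into a principal one.
\end{thmX}

This covers all bidegrees. Let $Q\simeq\mathbb P^1$ be the affine quadric $xy=z(1-z)$, and suppose that $\Omega_{Y/B}$ is trivial. Then $[X_+,\Sigma^{p,q}Y_+]$ is the summand cut out by the base points in
\[\Lk^r(X\times Q^a\times\Gm^c;\,Y\times\Gm^b),\qquad r>\delta,\quad r-a=p-q,\quad b-c=2q-p.\]
In particular, we obtain all motivic stable stems of $\mathbb Z$.

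Over a field the hypotheses on $X$ and $Y$ lose nothing. A smooth separated variety can be replaced by an affine Jouanolou device, and then by a vector bundle over it with trivial cotangent bundle. The finite morphism is given by Noether normalisation.

The main geometric input is the first part of the next theorem, which holds for all rings.

\begin{thmX}\label{B}
Let $B$ be any ring, $r\geq1$, $R$ a $B$-algebra, and $J\subset R$ an ideal.
\begin{enumerate}
\item A framed ideal over $R/J$ lifts to $R$ after stabilisation if and only if its class lifts to $\Lk^r(R;Y)$.
\item If $(R,J)$ is henselian, then $\Lk^r(R;Y)\cong\Lk^r(R/J;Y)$.
\item The functor $\Lk^r(-;Y)$ is left Kan extended from smooth $B$-algebras.
\end{enumerate}
\end{thmX}

So in the range of Theorem~\ref{A}, the same generators and relations compute the left Kan extension of stable cohomotopy to singular rings.

To pass from linkage to $\SH(B)$ we prove two statements about the presheaves of framed correspondences $\hfr(Y,\xi_r)$. Over any ring and for $r\geq1$, their Suslin complexes satisfy affine Nisnevich excision (Theorem~\ref{th:descent}). For $r\geq\delta$, the group completed Suslin complexes form an $\Omega$-spectrum on smooth affine schemes (Theorem~\ref{th:cancel}). The $\Omega$-spectrum property over a base is posed as a problem in \cite[\S1.1]{DKO}. Neither proof uses strict homotopy invariance. The final identification with the Thom spectrum is taken from \cite{Ho,E3}.

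\begin{remm}
The group $\Lk^r$ is modelled on the Euler class groups of Nori and Bhatwadekar--Sridharan \cite{BS}, which Asok and Fasel \cite{AF} compared with cohomotopy in top codimension. Residual intersections go back to the linkage of Peskine and Szpiro. The use of monic polynomials and of the dilation $t\mapsto e^Nt$ comes from the work of Suslin and Quillen on Serre's problem; see \cite{Lam}. Section~\ref{s:excision} is a non-linear version of the fibration arguments of Karoubi and Villamayor, and it feeds into the affine representability theory of Asok, Hoyois and Wendt \cite{AHW}.
\end{remm}

\subsection*{Structure of the text}
Section~\ref{s:linkage} is commutative algebra. It proves Theorem~\ref{B} and the homotopy invariance of $\Lk^r$. Section~\ref{s:excision} gives a general criterion for affine Nisnevich excision and applies it to framed correspondences. Section~\ref{s:cone} proves the cone and cancellation theorems on affine schemes. Section~\ref{s:result} deduces Theorem~\ref{A} and shows that Voevodsky's finite correspondences behave differently.

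\begin{notations}\
\begin{enumerate}
\item Rings are commutative. We evaluate presheaves on rings and on their spectra interchangeably, and we omit $\Sigma^\infty$.
\item $\LA E(X)=|E(X\times\Delta^\bullet)|$. An \emph{$\A^1$-equivalence} is a map that $\LA$ turns into an equivalence on the affine schemes under consideration.
\item $\hfr(Y,\xi)(X)$ is the space of spans $X\xleftarrow{f}W\xrightarrow{g}Y$ of derived schemes, with $f$ finite and quasi-smooth, together with a path $\mathcal L_f\simeq-g^*\xi$ in $K(W)$; see \cite[\S2.2]{E3}.
\item A \emph{Milnor square} is a pullback of rings $R_1\times_{R_0}R_2$ with $R_2\to R_0$ surjective.
\item A presheaf satisfies \emph{affine Nisnevich excision} if it is contractible on $\emptyset$ and takes the square formed by $R,R',R_f,R'_f$ to a homotopy pullback whenever $R\to R'$ is \'etale and $R/f\cong R'/f$.
\item $\theta(w)=3w^2-2w^3$. Thus $\theta\equiv0$ mod $w^2$ and $\theta\equiv1$ mod $(w-1)^2$.
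\end{enumerate}
\end{notations}

\section{Linkage of framed ideals}\label{s:linkage}

Throughout this section $B$ is any ring, $Y$ is as in the introduction, and $r\geq1$. We write $\Lk(R)=\Lk^r(R;Y)$, and $F(R)$ for the set of framed ideals of codimension $r$ modulo stabilisation.

We also use the set $\widetilde F(R)$ of finitely generated ideals $I\subset A_n(R)[t]$ with quotient finite over $R$ and with $n+r$ generators of $I/I^2$, again modulo stabilisation. These are the framed ideals of codimension $r-1$ for $Y\times\A^1$, where the entry with index $0$ is attached to the coordinate $t$. Setting $t=0$ gives a map $\widetilde F\to F$.

\subsection{Monic tuples and sums}\label{ss:sums}
Choose generators $1,b_1,\dots,b_l$ of the $B[x_1,\dots,x_d]$-module $\OO(Y)$. Give the $x_i$ and $t$ degree $1$. Give the $b_j$ a degree $c$ so large that each $b_ib_j$ is a $B[x]$-combination of $1,b_1,\dots,b_l$ of degree less than $2c$.

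For $A=A_n(R)$, let $A^{<D}$ be the $R$-span of the monomials of degree less than $D$. Monic means that $\varphi_i\in x_i^{D_i}+A^{<D_i}$ for $i\geq1$. Induction on the degree shows that $A/(\varphi_1,\dots,\varphi_n)$ is then finite over $R$.

If $\mathfrak a$ is finitely generated and $A/\mathfrak a$ is finite over $R$, then
\begin{equation}\label{eq:N}A=A^{<N}+\mathfrak a^2\qquad\text{for }N\gg0.\end{equation}
So for $D\geq N$, every element of $A$ is congruent modulo $\mathfrak a^2$ to an element of $x_j^D+A^{<N}$.

For framed ideals $u,v$ with disjoint supports, we write $u\sqcup v$ for the framed ideal in relation~(3). We call $u$ and $v$ \emph{linked} if $u\sqcup v$ is principal. If $u=(I,\omega)$ and $\varphi\equiv\omega$ mod $I^2$, then $V(I)$ is open and closed in $V(\varphi)$ by Nakayama's lemma. By \eqref{eq:N} we may take $\varphi$ monic. Hence every framed ideal is linked to another one.

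Write $u\cong v$ if $u$ and $v$ differ by stabilisation and elementary moves. Let $\tau_j$ be the translation by $1$ in the coordinate $x_j$.

\begin{lemma}\label{lm:sum}
The formula $u+v=u\sqcup\tau_jv$, where $x_j$ is a new variable, makes $F(R)/{\cong}$ a commutative monoid. One has $u+v\cong u\sqcup v$ whenever the right side is defined.
\end{lemma}
\begin{proof}
Let $\tau$ be the translation by a constant vector $a$ in the coordinates $x_i$ with $i>d$. We claim that $u\sqcup v\cong u\sqcup\tau v$ if both sides are defined.

Choose $e,e'\in I_u^2$ with $e\equiv1$ mod $I_v^2$ and $e'\equiv1$ mod $I_{\tau v}^2$. Add a variable $w$ and apply successively the automorphisms
\[w\mapsto w+e,\qquad x\mapsto x+\theta(w)a,\qquad w\mapsto w-e'.\]
On the first infinitesimal neighbourhood of either piece, each of them agrees with a constant translation. So their composite takes $u\sqcup v$ to $u\sqcup\tau v$, framings included.

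The claim gives independence of $j$, commutativity, associativity and the last assertion. Finally, a move on $u$ with coefficient $a$ is realised on $u\sqcup\tau_jv$ by the move with coefficient $(1-\theta(x_j))a$.
\end{proof}

The hypothesis $r\geq1$ enters through the next lemma. The entry $\varphi_0$ allows us to raise the degrees of the other entries without changing the framed ideal.

\begin{lemma}\label{lm:raise}
Let $\varphi$ be monic and $1\leq j\leq n$. There is $N$ with the following property. For every $D\geq N$, the framed ideal of $\varphi$ is also defined by a monic tuple that differs from $\varphi$ only in the entries $0$ and $j$, and whose entry $j$ lies in $x_j^D+A^{<N}$.
\end{lemma}
\begin{proof}
The framed ideal does not change if one entry is altered by an element of the square of the ideal generated by the others. First replace $\varphi_0$ by $\varphi_0'=\varphi_0+\varphi_j^m$, where $m\geq2$ is so large that $\varphi_0'\in x_j^{mD_j}+A^{<mD_j}$. The ideal $\mathfrak a$ generated by $\varphi_0'$ and the $\varphi_i$ with $i\geq1$, $i\neq j$, has finite quotient. Now alter $\varphi_j$ modulo $\mathfrak a^2$ using \eqref{eq:N}.
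\end{proof}

\begin{corollary}\label{cor:principal}
If $c,c'$ are principal framed ideals of $A_n(R)$, then $c\sqcup\tau_{n+1}c'$ is principal.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lm:raise} for $j=1,\dots,n$ in turn. We obtain tuples $\varphi,\varphi'$ defining $c,c'$ such that $\varphi_i,\varphi'_i\in x_i^{D_i}+A^{<D_i-3}$ with common exponents $D_i$. Put $s=x_{n+1}$ and $p=s^2+s-1$, and define
\[\chi_i=(1-\theta(s))\varphi_i+\theta(s)\varphi_i'\quad(1\leq i\leq n),\qquad\chi_{n+1}=s(s-1)p.\]
The polynomials $s^2$, $(s-1)^2$, $p$ are pairwise comaximal. For $i\leq0$, choose $\chi_i$ congruent to $\varphi_i$, $\varphi_i'$, $1$ modulo them respectively. We have $\chi_{n+1}\equiv s$ mod $s^2$ and $\chi_{n+1}\equiv s-1$ mod $(s-1)^2$. So $\chi$ is monic and defines $c\sqcup\tau_{n+1}c'$.
\end{proof}

Thus the principal classes form a submonoid of $F(R)/{\cong}$. The quotient is a group because links exist, so it equals $\Lk(R)$. In particular $F(R)\to\Lk(R)$ is surjective, and $[u]=[v]$ if and only if $u+c\cong v+c'$ for some principal $c,c'$.

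\subsection{Lifting properties}
In this subsection $\widetilde A\to A$ is one of the surjections
\[\text{(a)}\ \ A_n(R)\to A_n(R/J),\qquad\qquad\text{(b)}\ \ A_n(R)[t]\to A_n(R),\quad t\mapsto0.\]
A vertical bar denotes restriction of framed ideals along it. Elementary moves lift to $\widetilde A$. Monic tuples lift as well; in case (b) one replaces $\varphi_0$ by $\varphi_0+t^D$ with $D$ large.

\begin{lemma}\label{lm:links}
Let $u$ be a framed ideal of $\widetilde A$, and let $v$ be linked to $u|$. Then $v=\tilde v|$ for some $\tilde v$ linked to $u$.
\end{lemma}
\begin{proof}
Write $u=(I,\omega)$, and choose $N$ with $\widetilde A=\widetilde A^{<N}+I^2$. By Lemma~\ref{lm:raise}, $u|\sqcup v$ is defined by a monic tuple $\varphi$ whose exponents exceed $N+1$. Lift it to a monic tuple $\Phi$ with the same property.

In case (a) the entries of $\Phi-\omega$ lie in $J\widetilde A+I^2=J\widetilde A^{<N}+I^2$. In case (b) they lie in $t\widetilde A^{<N}+I^2$. After subtracting the first summands, $\Phi$ is still a monic lift of $\varphi$, and $\Phi\equiv\omega$ mod $I^2$. Let $\tilde v$ be the complement of $u$ in the framed ideal of $\Phi$.
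\end{proof}

\begin{proposition}\label{prop:lift}
Let $u$ be a framed ideal of $\widetilde A$, and let $v$ be a framed ideal of $A$ with $[v]=[u|]$. After stabilisation, $v=\tilde v|$ for some $\tilde v$. In case \textup{(a)} one can take $[\tilde v]=[u]$.
\end{proposition}
\begin{proof}
We have $u|+c\cong v+c'$ with $c,c'$ principal. Add a principal lift of $c$ to $u$ and lift the elementary moves. We may then assume that $u|=v\sqcup\tau_{n+1}c'$, where $v$ and $c'$ are defined in $n$ variables.

Choose $w$ in $n$ variables linked to $v$. By Corollary~\ref{cor:principal}, $w$ is also linked to $u|$. Lemma~\ref{lm:links} lifts $w$ to some $\tilde w$ linked to $u$. A second application lifts $v$ to some $\tilde v$ linked to $\tilde w$. In case (a) we get $[\tilde v]=-[\tilde w]=[u]$.
\end{proof}

\begin{proposition}\label{prop:zero}
For $u\in F(R)$ the following are equivalent:
\begin{enumerate}
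\item[(i)] $[u]=0$;
\item[(ii)] $u$ lies in the image of $\widetilde F(R)$;
\item[(iii)] $u\cong c$ for a principal $c$.
\end{enumerate}
\end{proposition}
\begin{proof}
Clearly (iii) implies (i). Case (b) of Proposition~\ref{prop:lift}, applied to the empty framed ideal, shows that (i) implies (ii).

Suppose that $u$ is the restriction of $(I,\omega)\in\widetilde F(R)$, and rename $t=x_{n+1}$. After row operations, the stabilisation of $u$ is $(I+(t),(\omega,t))$. Three more row operations replace the entries $(\omega_0,t)$ in positions $(0,n+1)$ by $(-t,\omega_0)$.

Lift the $n+r$ entries coming from $\omega$ to a tuple $\psi$ in $I$. By \eqref{eq:N} we can make it monic in the positions $1,\dots,n+1$. Then $V(\psi)=V(I)\sqcup Z$. In position $0$, insert a function that is congruent to $-t$ modulo $I^2$ and equal to $1$ on $Z$. The resulting monic tuple defines our framed ideal.
\end{proof}

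\begin{proof}[Proof of Theorem~\ref{B}]
Part (1) follows from Proposition~\ref{prop:lift}.

Let $(R,J)$ be henselian. A framed ideal over $R/J$ is an open and closed part of a principal one. Lift the monic tuple. Its zero locus is finite over $R$, so the decomposition lifts too. This gives surjectivity in (2). If $[u|]=0$, then Proposition~\ref{prop:lift} gives $[u]=[\tilde v]$ with $\tilde v|$ empty. By Nakayama's lemma $\tilde v$ is empty.

For (3), note that $\Lk$ commutes with filtered colimits. Any map $P\to R$ from a smooth algebra factors as $P\to P'\to R$, where $P'$ is ind-smooth and $P'\to R$ is a henselian surjection. Indeed, one henselises a polynomial algebra over $P$ that surjects onto $R$. By (2), every class over $R$ comes from a smooth algebra, and a class over $P$ that vanishes over $R$ vanishes over an intermediate smooth algebra. Since smooth algebras are closed under tensor products, (3) follows.
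\end{proof}

\subsection{Homotopy invariance}
Recall that every \'etale $R$-algebra has a presentation $R'=R[z_1,\dots,z_l]/(p_1,\dots,p_l)$ whose Jacobian matrix is invertible in $R'$.

\begin{proposition}\label{prop:etale}
For such a presentation, let $h\in F(R'[t])$ be empty over $t=0$. Then $[h]$ lifts to $\Lk(R[z,t])$.
\end{proposition}
\begin{proof}
We cut $h$ off near the boundary of $V=\Spec R'$ and then transfer it. By Zariski's main theorem, $V$ is open in a finite $R$-scheme $\overline V=\Spec\overline R$. The diagonal is open and closed in $\overline V\times_RV$, and this product is closed in $\overline V\times\A^l$. So there is $e\in\overline R[z]$ that equals $1$ on the diagonal, and vanishes on the rest of $\overline V\times_RV$ and on $(\overline V-V)\times\A^l$. Then $\overline R[z]_e=R'[z]_e$. Let $h'\in F(R'[z,t])$ be the pullback of $h$ along $t\mapsto e^Nt$.

We claim that for $N\gg0$ the support $W'$ of $h'$ is finite over $R[z,t]$. By Nakayama's lemma, $1=tg(t)$ on the support of $h$ for some $g\in R'[t]$. On $W'$ we therefore have
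\[1=e\cdot e^{N-1}tg(e^Nt).\]
For large $N$ the second factor lies in the image $C$ of $\overline R[z,t]$ in $\OO(W')$. So $e$ is invertible in $C$, and $C$ contains the image of $R'[z,t]$. Hence $\OO(W')$ is finite over $C$, which proves the claim.

Write the coefficient ring $R'$ of $R'[z,t]$ as $R[z']/(p(z'))$, and regard $z'$ as $l$ new variables $x_i$. Let $\tilde p$ be the product of $p(z')$ with a lift of the inverse Jacobian matrix. The ideal of $W'$ in $A_{n+l}(R[z,t])$, framed by a lift of the framing of $h'$ and by $\tilde p$, is an element $H\in F(R[z,t])$.

Now restrict $H$ to $p(z)=0$. Off the diagonal $z'=z$ we have $e=0$, so $H$ is empty there. On the diagonal $e=1$, and $\tilde p\equiv z'-z$ mod $(z'-z)^2$. So the restriction differs from the stabilisation of $h$ by the substitution $z'\mapsto z'-z$ and by row operations.
\end{proof}

\begin{theorem}\label{th:invariance}
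Let $B$ be noetherian of dimension $\delta<r$. Then $\Lk(B[s_1,\dots,s_m])=0$ for all $m$, and $\Lk(R)\cong\Lk(R[t])$ for every smooth $B$-algebra $R$.
\end{theorem}
\begin{proof}
Let $R=B[s_1,\dots,s_m]$ and $u=(I,\omega)\in F(R)$. Choose monic $\varphi_1,\dots,\varphi_n$ with $\varphi_i\equiv\omega_i$ mod $I^2$. Then choose $\varphi_0,\dots,\varphi_{1-r}$ successively in $\omega_i+I^2$. By prime avoidance, we can take each of them outside those minimal primes over the previously chosen entries that do not contain $I$.

Let $v$ be the resulting link of $u$. Every prime containing $I_v$ has height at least $r$ in the finite $R$-algebra $A/(\varphi_1,\dots,\varphi_n)$. By lying over and incomparability, $\mathfrak a=I_v\cap R$ has height at least $r>\delta$. If $m=0$, this means that $v$ is empty.

If $m>0$, we use Suslin's theorem \cite[III.3.3]{Lam}: after a change of variables, an ideal of $B[s_1,\dots,s_m]$ of height greater than $\dim B$ contains a polynomial monic in $s_m$. So we may assume that the support of $v$ is finite over $B[s_1,\dots,s_{m-1}]$. The pullback of $v$ along $s_m\mapsto s_m+t$ is then finite over $R$. It is an element of $\widetilde F(R)$ restricting to $v$. By Proposition~\ref{prop:zero}, $[u]=-[v]=0$.

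Now let $X\subset\A^m_B$ be smooth and closed. Choose a splitting of the normal sequence. The addition map from the normal bundle to $\A^m_B$ is \'etale along the zero section. So $X$ is a retract of an affine scheme $V$ that is \'etale over $\A^m_B$, and it suffices to treat $V$.

A class on $V\times\A^1$ that vanishes at $t=0$ is represented by a framed ideal that is empty over $t=0$, by Proposition~\ref{prop:lift}. By Proposition~\ref{prop:etale} it comes from $\Lk(\A_B^{m+l+1})=0$.
\end{proof}

\section{Affine Nisnevich excision}\label{s:excision}

\subsection{A general lemma}
Throughout this subsection $E$ is a presheaf of sets on affine $B$-schemes. It is equipped with a map $[-]\colon E\to\Lambda$ to a presheaf of abelian groups, and with an element $0\in E(B)$ of class zero. We assume the following.
\begin{itemize}
\item[(Glue)] $E(\emptyset)=*$, and $E$ preserves Milnor squares and filtered colimits of rings.
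\item[(Lift)] For every closed immersion $X_0\subset X$, the map $E(X)\to E(X_0)\times_{\Lambda(X_0)}\Lambda(X)$ is surjective.
\item[(\'Et)] For $R'=R[z]/(p)$ as in Proposition~\ref{prop:etale}, every element of $E(R'[t])$ that equals $0$ at $t=0$ lifts to $E(R[z,t])$.
\end{itemize}

The first step is to construct a substitute for $a-b+c$, that is, a Mal'tsev operation. It is classical that such an operation fills horns.

\begin{lemma}\label{lm:maltsev}
Let $X_1,X_2\subset X$ be closed, and let $a,b,c\in E(X)$ satisfy $a=b$ on $X_1$ and $b=c$ on $X_2$. Then some element of $E(X)$ equals $c$ on $X_1$ and $a$ on $X_2$.
\end{lemma}
\begin{proof}
Glue three copies of $X$, the first two along $X_1$ and the last two along $X_2$. We get an affine scheme $T$, and $a,b,c$ glue to $u\in E(T)$. It suffices to find $\mu\in E(T^3)$ with
\[\mu(p,p,q)=u(q),\qquad\mu(p,q,q)=u(p).\]

By (Lift) there is $\mu_1\in E(T^3)$ of class $[u(p_1)]-[u(p_2)]+[u(p_3)]$ that satisfies the first identity. Let $\rho\colon T^3\to T'$ be the pushout, in affine schemes, of the projection $\{(p,p,q)\}\to T$ to $q$. By (Glue), $\mu_1=\rho^*u'$ for some $u'\in E(T')$.

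Choose a closed immersion $\iota$ of $T^2$ into an affine space $\A$, possibly of infinite dimension. Then
\[T^2\to T'\times\A,\qquad(p,q)\mapsto(\rho(p,q,q),\iota(p,q)),\]
is a closed immersion, and $u'$ restricts along it to an element of class $[u(p)]$. By (Lift) there is $\Theta\in E(T'\times\A)$ that restricts to $u(p)$ itself.

Choose $\lambda\colon T^3\to\A$ with $\lambda(p,q,q)=\iota(p,q)$ and $\lambda(p,p,q)=\iota(q,q)$. This is possible because the two prescriptions agree on the small diagonal. Since $\rho(p,p,q)=\rho(q,q,q)$, the element $\mu=(\rho,\lambda)^*\Theta$ satisfies both identities.
\end{proof}

\begin{lemma}\label{lm:kan}
Each simplicial set $E(X\times\Delta^\bullet)$ is a Kan complex. For $X=\Spec R[z]$ and $X_0=\Spec R'$ as in \textup{(\'Et)}, the map $E(X\times\Delta^\bullet)\to E(X_0\times\Delta^\bullet)$ is a Kan fibration.
\end{lemma}
\begin{proof}
Identify the simplex with $\Delta=\A^m$, so that the horn is the union $H$ of the coordinate hyperplanes $H_i$. By (Glue), a horn in $E(X\times\Delta^\bullet)$ is an element $w\in E(X\times H)$.

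Suppose that $a\in E(X\times\Delta)$ agrees with $w$ on $H_1\cup\dots\cup H_{i-1}$. Let $p_i\colon\Delta\to H_i$ be the projection. Lemma~\ref{lm:maltsev}, applied to $(a,p_i^*a,p_i^*w)$, gives an element that agrees with $w$ on $H_1\cup\dots\cup H_i$. The first claim follows by induction.

For the second claim we must extend an element $w\in E(U)$ to $X\times\Delta$, where
\[U=(X\times H)\cup(X_0\times\Delta).\]
Choose $a\in E(X\times\Delta)$ extending $w|_{X\times H}$. By (Lift) there is $w'\in E(U)$ of class $[w]-[a]$ that equals $0$ on $X\times H$. By (Lift) again, it suffices to extend $w'$.

Let $T=\Spec(B+t_1\cdots t_mB[t_1,\dots,t_m])$ be the scheme obtained from $\Delta$ by collapsing $H$. By (Glue), $w'|_{X_0\times\Delta}$ descends to $X_0\times T$, and it equals $0$ at the vertex. The grading gives a contraction $T\times\A^1\to T$ to the vertex. Pull back along this contraction, apply (\'Et) over $R\otimes\OO(T)$, and evaluate at $1\in\A^1$. This gives an extension $b\in E(X\times T)$.

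Its value $b_0\in E(X)$ at the vertex equals $0$ on $X_0$. Lemma~\ref{lm:maltsev}, applied to $(b,b_0,0)$ on $X\times\Delta$, gives the required extension of $w'$.
\end{proof}

\begin{lemma}[Main lemma]\label{lm:main}
The presheaf $\LA E$ satisfies affine Nisnevich excision.
\end{lemma}
\begin{proof}
Let $R'=R[z]/(p)$ be \'etale over $R$ with $R/f\cong R'/f$, and put $P=R_f[z]\times_{R_f'}R'$. By (Glue), Lemma~\ref{lm:kan} and $\A^1$-invariance, $\LA E(P)$ is the homotopy pullback of
\[\LA E(R_f)\to\LA E(R'_f)\leftarrow\LA E(R').\]
It remains to show that $P$ is a filtered colimit of polynomial $R$-algebras, for then $\LA E(R)\simeq\LA E(P)$.

Let $\zeta^{(0)}\in(R')^l$ be the image of $z$. Write inductively $\zeta^{(i)}=a_i+f\zeta^{(i+1)}$ with $a_i\in R^l$. Let $P'$ be the colimit of the polynomial rings $R[z^{(i)}]$ along the maps $z^{(i)}\mapsto a_i+fz^{(i+1)}$, where $z^{(0)}=z$. Then $P'_f=R_f[z]$. Over $R'$, the transition maps multiply the coordinates $z^{(i)}-\zeta^{(i)}$ by $f$. Hence
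\[P'\otimes_RR'=R'_f[z]\times_{R'_f}R'.\]
Tensoring $R=R_f\times_{R'_f}R'$ with the flat $R$-algebra $P'$ now gives $P'=P$.
\end{proof}

\subsection{Framed correspondences}
Let $E(R)$ be the set of pairs $(\varphi,W)$ modulo stabilisation, where $\varphi\in A_n(R)^{n+r}$ and $W\subset V(\varphi)$ is open, closed and finite over $R$. There are maps
\begin{equation}\label{eq:models}F\longleftarrow E\longrightarrow\hfr(Y,\xi_r).\end{equation}
The first takes the ideal of $W$, framed by $\varphi$. The second takes the corresponding part of the derived zero locus of $\varphi$.

We use the following standard criterion, which follows from the universality of colimits. A map of presheaves $\mathcal E\to\mathcal F$ is an $\A^1$-equivalence if $\LA\mathcal E_b(T)$ is contractible for every $T$ and every $b\in\mathcal F(T)$, where $\mathcal E_b$ is the fibre over $b$.

We call a fibre \emph{convex} if $\mathcal E_b(T\times\Delta^\bullet)$ is a non-empty torsor under $M\otimes\OO(\Delta^\bullet_{\mathbb Z})$ for a connective module $M$. Convex fibres satisfy the criterion, because $\OO(\Delta^\bullet_{\mathbb Z})$ is contractible.

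The next lemma is a variant of the comparisons in \cite[\S2]{E1} and \cite[\S2]{E3}.

\begin{lemma}\label{lm:compare}
For $r\geq0$, both maps in \eqref{eq:models} satisfy this criterion on affine schemes.
\end{lemma}
\begin{proof}
The fibre over $(I,\omega)\in F$ is $\{\varphi:\varphi\equiv\omega\bmod I^2\}$, which is convex. We build the fibre over a derived correspondence $W$ in three steps.

First we choose a closed immersion $W\to\Spec A_n(R)$ over $Y_R$, that is, a suitable tuple of functions $i$. Fix one such tuple $i_0$. The homotopies $(i,si_0)$ and $(si,i_0)$ contract the space of these choices in the colimit over $n$.

The framing is now a path $\mathcal N\simeq\OO^{n+r}$ in $K(W)$, where $\mathcal N$ is the conormal bundle. Next we lift it to a stable trivialisation of $\mathcal N$. The lifts form a non-empty torsor under the fibre of $GL(W)\to\Omega K(W)$. The map from $BGL(W)$ to the zero component of $K(W)$ is acyclic \cite[Lemma 2.1.1]{E3}. It remains acyclic after $\LA$. It then becomes an equivalence, because $\pi_1\LA BGL$ is abelian. Realisation preserves fibre sequences over connected bases, so the space of lifts is $\A^1$-contractible.

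Finally we choose equations. Let $\mathcal I$ be the fibre of $A_n(R)\to\OO_W$. A point $\varphi$ of $\mathcal I^{n+r}$ gives a closed immersion of $W$ into the derived zero locus of $\varphi$. This immersion is open if and only if $\varphi$ maps to a basis of $\mathcal N$. So the remaining choice is a lift of the given basis along $\mathcal I^{n+r}\to\mathcal N^{n+r}$. This map is surjective on $\pi_0$, so the fibre is convex.
\end{proof}

\begin{theorem}\label{th:descent}
For any ring $B$ and $r\geq1$, the presheaf $\LA\hfr(Y,\xi_r)$ on affine $B$-schemes is group-like and satisfies affine Nisnevich excision. On smooth $B$-schemes,
\[L_{\mathrm{mot}}\hfr(Y,\xi_r)\simeq L_{\mathrm{zar}}\LA\hfr(Y,\xi_r),\]
and $L_{\mathrm{zar}}$ does not change the values on affine schemes.
\end{theorem}
\begin{proof}
We check the hypotheses of Lemma~\ref{lm:main} for $E\to\Lk$, taking for $0$ any pair with empty support. The ideal $I^2$ surjects onto its image under a quotient of $R$. So (Lift) for $E$ follows from Proposition~\ref{prop:lift}. Then (\'Et) follows from Proposition~\ref{prop:etale}. Compatibility with filtered colimits is clear.

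Let $R=R_1\times_{R_0}R_2$ be a Milnor square, and let $J=\ker(R\to R_1)$. Tuples glue because $Y$ is flat over $B$. For an $R$-module $C$, put $C_i=C\otimes_RR_i$. Multiplication by an element of $J$ factors through $C_2$, so $J$ kills $\ker(C\to C_2)$. This has two consequences. For an algebra $C$, the surjection $C\to C_1\times_{C_0}C_2$ has square-zero kernel, so idempotents glue. A module with $C_1=C_2=0$ vanishes, so finiteness can be checked on $C_1$ and $C_2$. This proves (Glue).

Excision now follows from Lemmas~\ref{lm:main} and~\ref{lm:compare}.

Elementary moves are $\A^1$-homotopic to the identity. A principal framed ideal is homotopic to the empty one, by moving $\varphi_0$ linearly to $1$. So there is a surjection of monoids
\begin{equation}\label{eq:pi0}\Lk(R)\to\pi_0\LA F(R)\cong\pi_0\LA\hfr(Y,\xi_r)(R),\end{equation}
and the target is a group.

The last assertion follows from \cite[Theorem 3.3.4, Lemma 5.1.2]{AHW}. These say that if a presheaf is $\A^1$-invariant and satisfies affine Nisnevich excision on smooth affine schemes, then its Zariski sheafification is a motivic space with the same values on them.
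\end{proof}

\section{Cone and cancellation theorems}\label{s:cone}

Throughout this section
\begin{itemize}
\item $B$ is noetherian of dimension $\delta$, and $r\geq\delta$;
\item presheaves are defined on smooth affine $B$-schemes;
\item $C_r(X;U)$ is the connective spectrum $\LA\hfr(Y\times U,\xi_r)(X)^{\mathrm{gp}}$, and $C_r(X)=C_r(X;\Spec B)$.
\end{itemize}

\subsection{The cone theorem}
The following is a sectionwise form of the cone theorem of Garkusha, Neshitov and Panin \cite{GNP}. Its $K$-theoretic prototype is due to Grayson \cite{Gr}.

\begin{theorem}\label{th:cone}
Taking the derived fibre over $0\in\A^1$ gives a cofibre sequence
\[C_r(X;\Gm)\to C_r(X;\A^1)\to\tau_{\geq1}C_{r+1}(X).\]
\end{theorem}
\begin{proof}
We use $F$, $\widetilde F$ and $\Lk$ in codimension $r+1$. Let $F^0\subset F$ consist of the framed ideals of class zero. By Theorem~\ref{th:invariance}, the class of a simplex of $F(X\times\Delta^\bullet)$ is determined by any of its vertices. Together with \eqref{eq:pi0}, this shows that $\LA F^0(X)$ is the zero component of $C_{r+1}(X)$.

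A correspondence to $Y\times\A^1$ over a noetherian ring has finitely many connected components. It is uniquely the sum of a correspondence to $Y\times\Gm$ and of a \emph{minimal} one, all of whose components meet $t=0$. So the cofibre $\mathcal G$ of the map of $\mathbb E_\infty$-monoids
\[\hfr(Y\times\Gm,\xi_r)\to\hfr(Y\times\A^1,\xi_r)\]
is obtained by discarding the components on which $t$ is invertible.

Let $G$ be the analogous quotient of $\widetilde F$. Minimal correspondences remain minimal over polynomial extensions. So the fibres in Lemma~\ref{lm:compare} are unchanged by passing to these quotients, and $\LA\mathcal G\simeq\LA G$. It therefore suffices to show that $G\to F^0$ is an $\A^1$-equivalence. Indeed, $\LA\mathcal G$ is then connected, so it is also the cofibre of the group completions.

Fix $u\in F^0(R)$, and let $G_u$ be the fibre over $u$. Elementary moves act compatibly on $G$ and $F^0$. By Proposition~\ref{prop:zero} we may thus assume that $u$ is principal.

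Take finitely many simplices $z_j$ of $G_u(R[\Delta^\bullet])$, defined in a common number $n$ of variables. Choose $N$ as in \eqref{eq:N} for all their ideals. Define $u$ by a monic tuple with exponents greater than $N+1$, and lift it to a monic tuple $\Phi$ in $A_n(R)[t]$ with the same property. Consider the convex presheaf on $R$-algebras
\[P(R')=\Phi+\big(t\cdot A_n(R')[t]^{<N}\big)^{n+r+1}.\]
Its elements are monic tuples that restrict to $u$, so there is a map $P\to G_u$.

By the proof of Lemma~\ref{lm:links}, some element of $P$ defines $z_j\sqcup z'_j$ with $z'_j$ empty over $t=0$. So the image $P'$ of $P\to G_u$ contains all the $z_j$.

If a section of $P'$ has minimal representative $(I,\omega)$, then the fibre of $P\to P'$ over it is $\{\Psi\in P:\Psi\equiv\omega\bmod I^2\}$. This is convex. Hence $P'(R[\Delta^\bullet])$ is contractible. Every finite set of simplices of $G_u(R[\Delta^\bullet])$ thus lies in a contractible simplicial subset, and the fibre criterion applies.
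\end{proof}

\subsection{The cancellation theorem}
For a presheaf of spectra $C$, put
\[\Omega_TC(X)=\tau_{\geq0}\operatorname{fib}\big(C(X\times\A^1)\to C(X\times\Gm)\big).\]
The product with the origin of $\A^1$, framed by the coordinate, defines $\sigma\colon C_r\to\Omega_TC_{r+1}$. The proof below uses Voevodsky's cancellation divisors \cite{Vo}, which were adapted to framed correspondences in \cite{AGP}.

\begin{theorem}\label{th:cancel}
The map $\sigma\colon C_r(X)\to\Omega_TC_{r+1}(X)$ is an equivalence.
\end{theorem}
\begin{proof}
Put $D_r(X)=C_r(X\times\Gm;\Gm)$. By $\A^1$-invariance, the point $1\in\Gm$ splits the map in the definition of $\Omega_T$. So $\Omega_TC_{r+1}$ is the untruncated fibre of the same map for $\tau_{\geq1}C_{r+1}$. Theorem~\ref{th:cone} identifies this fibre with the summand of $D_r$ that is reduced in both copies of $\Gm$. Let $j\colon\Omega_TC_{r+1}\to D_r$ be the inclusion.

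The map $\sigma$ is the product with the identity of the pair $(\A^1,\Gm)$, followed by the derived fibre over $0$. Hence $\iota=j\sigma$ is the product with $\mathrm{id}_{\Gm}-1$, where $1\colon\Gm\to\Gm$ is the constant map.

Let $t$ and $y$ be the coordinates on the source and the target copies of $\Gm$. Let $D_r^{(N)}$ be defined by those correspondences on which the zero locus of $t^m-y$ is finite over $X$ for all $m\geq N$. On any correspondence, $y$ and $y^{-1}$ are integral over $\OO(X)[t^{\pm1}]$. Substituting $y=t^m$ with $m$ large turns their equations into integral equations for $t$ and $t^{-1}$ over $\OO(X)$. So $D_r=\operatorname{colim}_ND_r^{(N)}$.

The derived zero locus of $t^N-y$ defines a map $\rho_N\colon D_r^{(N)}\to C_r$. For $N\geq2$, the composite $\rho_N\iota$ is multiplication by
\[\varepsilon=[V(t^N-t)\cap\Gm]-[V(t^N-1)].\]
The polynomials $t^N-t$ and $t^N-1$ are homotopic through monic polynomials, and the first has derivative $-1$ at the origin. So $\varepsilon=-\langle-1\rangle$, which is a unit. It follows that $\sigma$ is injective on homotopy groups.

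For surjectivity, consider the two maps
\[\Omega_T(\sigma),\ \sigma'\colon\ \Omega_TC_{r+1}\to\Omega_T\Omega_TC_{r+2},\]
which insert the origin in the first and in the second coordinate respectively. By Theorem~\ref{th:descent}, the target is the space of maps from $X_+\wedge\A^2/(\A^2-0)$ to $L_{\mathrm{mot}}\hfr(Y,\xi_r+\OO^2)$. The two maps differ by the transpositions of $\A^2$ and of $\OO^2$.

Elementary matrices act trivially up to homotopy. So each transposition can be replaced by the change of sign in the coordinate occupied by the origin. The two changes of sign together fix the framed origin. Hence $\Omega_T(\sigma)\simeq\sigma'$.

The map $\sigma'$ is defined on $D_r$ and $D_r^{(N)}$ as well, and it commutes with $j$ and $\rho_N$. For $\beta\in\pi_i\Omega_TC_{r+1}(X)$ we obtain
\[\sigma'(j\beta)=\Omega_T(\iota)\beta\quad\text{in }\pi_i\Omega_TD_{r+1}(X).\]
This equality already holds in $\pi_i\Omega_TD^{(N)}_{r+1}(X)$ for some $N$. Applying $\rho_N$ gives $\sigma(\rho_Nj\beta)=\varepsilon\beta$. Since $\varepsilon$ is invertible and commutes with $\sigma$, the class $\beta$ lies in the image of $\sigma$.
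\end{proof}

\section{The presentation over base rings}\label{s:result}

\subsection{Proof of Theorem~\ref{A}}
We use three known facts, valid over any base.
\begin{enumerate}
\item The functor $\SH(B)\to\SH^{\mathrm{fr}}(B)$ is an equivalence \cite[Theorem 18]{Ho}.
\item The motivic localisation of a presheaf with framed transfers is computed on the underlying presheaf \cite[\S3.2]{E1}.
\item For $Y$ smooth and $\xi$ of non-negative rank, the Thom spectrum of $\xi$ is the framed suspension spectrum $\Sigma^\infty_{\mathrm{fr}}\hfr(Y,\xi)$. This equivalence is compatible with products, and for a vector bundle it is induced by the zero section \cite[\S3]{E3}.
\end{enumerate}

\begin{proposition}\label{prop:spaces}
Let $B$ be noetherian of dimension $\delta$, and let $r\geq\delta$. For every smooth affine $B$-scheme $X$,
\[\LA\hfr(Y,\xi_r)(X)^{\mathrm{gp}}\simeq\mathrm{Map}_{\SH(B)}(X_+,\Th_r(Y)).\]
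\end{proposition}
\begin{proof}
The maps $\sigma$ make $(L_{\mathrm{mot}}\hfr(Y,\xi_{r+i}))_{i\geq1}$ a prespectrum of framed motivic spaces. By (3), its structure maps become equivalences after $\Sigma^\infty_{\mathrm{fr}}$, so it represents $\Th_r(Y)$. By (2) and Theorems~\ref{th:descent} and~\ref{th:cancel}, it is an $\Omega$-spectrum. Its zeroth space on $X$ is therefore $\Omega_TC_{r+1}(X)\simeq C_r(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Here $r>\delta\geq0$, so no group completion is needed, by Theorem~\ref{th:descent}. Proposition~\ref{prop:spaces} and \eqref{eq:pi0} give a surjection
\[\Lk^r(X;Y)\to\pi_0\LA F(X)\cong[X_+,\Th_r(Y)].\]
By Theorem~\ref{th:invariance}, homotopic framed ideals have the same class in $\Lk^r(X;Y)$. So this surjection is an isomorphism. The remaining assertions are the surjectivity of $F\to\Lk^r$ and Proposition~\ref{prop:zero}.
\end{proof}

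\subsection{Finite correspondences}
The results of \cite{DS} hold for framed correspondences and for Voevodsky's finite correspondences alike. By Proposition~\ref{prop:spaces} with $r=0$, every stable morphism between smooth varieties over a field, with affine source, is a difference of framed correspondences. The analogous statement for $\mathbf{DM}$ is false.

\begin{proposition}
There is a smooth affine complex variety $X$ such that the map
\[\mathrm{Cor}(X,\mathbb P^1\times\Gm)\to\mathrm{Hom}_{\mathbf{DM}(\mathbb C)}\big(M(X),M(\mathbb P^1\times\Gm)\big)\]
is not surjective.
\end{proposition}
\begin{proof}
We use the Atiyah--Hirzebruch obstruction. Let $X$ be an affine Jouanolou device of $((\A^3-0)/\mu_2)^2$, so that $X(\mathbb C)\simeq\mathbb{RP}^5\times\mathbb{RP}^5$. The two double covers give classes $u_1,u_2\in H^{1,1}(X,\mathbb Z/2)$. Let $\alpha\in H^{3,2}(X,\mathbb Z)$ be the Bockstein of $u_1u_2$. Its Betti class modulo $2$ is $u_1^2u_2+u_1u_2^2$. Hence
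\[\mathrm{Sq}^3\alpha=u_1^4u_2^2+u_1^2u_2^4\neq0.\]

The motive $\mathbb Z(2)[3]$ is a summand of $M(\mathbb P^1\times\Gm)$. So $\alpha$ is the pullback of $c_1(\OO(1))\cdot[t]$ along a morphism in $\mathbf{DM}(\mathbb C)$.

Suppose that this morphism is a finite correspondence, and resolve the singularities of its components. The Betti class of $\alpha$ is then an integer combination of classes $f_*(c_1(L)\cdot[y])$. Here $f$ is a proper map from a smooth variety, $L$ is a line bundle and $y$ is a unit. Such classes lift to $MU^3(X(\mathbb C))$, so $\mathrm{Sq}^3$ kills them. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGP} A. Ananyevskiy, G. Garkusha, I. Panin, Cancellation theorem for framed motives of algebraic varieties, Adv. Math. 383 (2021).
\bibitem{AF} A. Asok, J. Fasel, Euler class groups and motivic stable cohomotopy, J. Eur. Math. Soc. 24 (2022).
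\bibitem{AHW} A. Asok, M. Hoyois, M. Wendt, Affine representability results in $\A^1$-homotopy theory I: vector bundles, Duke Math. J. 166 (2017).
\bibitem{BS} S. M. Bhatwadekar, R. Sridharan, The Euler class group of a Noetherian ring, Compositio Math. 122 (2000).
\bibitem{Dr} A. Druzhinin, Strict homotopy invariance via compactified homotopies and correspondences, and fibres of essentially smooth schemes over one-dimensional base schemes, preprint (2021).
\bibitem{DKO} A. Druzhinin, H. Kolderup, P. A. {\O}stv{\ae}r, The trivial fiber topology and framed motives over the integers, arXiv:2012.07365.
\bibitem{DS} A. Druzhinin, V. Sosnilo, Zariski-local framed $\A^1$-homotopy theory, arXiv:2108.08257.
\bibitem{E1} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, Motivic infinite loop spaces, Camb. J. Math. 9 (2021).
\bibitem{E3} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, Modules over algebraic cobordism, Forum Math. Pi 8 (2020).
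\bibitem{GNP} G. Garkusha, A. Neshitov, I. Panin, Framed motives of relative motivic spheres, Trans. Amer. Math. Soc. 374 (2021).
\bibitem{GP} G. Garkusha, I. Panin, Framed motives of algebraic varieties (after V. Voevodsky), J. Amer. Math. Soc. 34 (2021).
\bibitem{Gr} D. Grayson, Weight filtrations via commuting automorphisms, $K$-Theory 9 (1995).
\bibitem{Ho} M. Hoyois, The localization theorem for framed motivic spaces, Compositio Math. 157 (2021).
\bibitem{Lam} T. Y. Lam, Serre's problem on projective modules, Springer, 2006.
\bibitem{Vo} V. Voevodsky, Cancellation theorem, Doc. Math., Extra Volume Suslin (2010).
\end{thebibliography}
\end{document}
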